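\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}

\title{Interface fluctuation models in harmonic coordinates}
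\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hairer and Xu showed that weakly asymmetric interface models with a general even
nonlinearity rescale to the KPZ equation. We give a short proof which uses neither
regularity structures nor diagrams, and which does not take the quadratic or polynomial
case as an input. Its main ingredient is a bound on the harmonic coordinate of the
linearised equation, obtained by applying Gaussian concentration to that coordinate
itself. We also find the exact range of exponents for which the convergence holds in the
parabolic H\"older norm up to time zero.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Weak universality of KPZ}

Consider a one-dimensional interface which is smoothed locally, is driven by short range
noise, and grows at a speed depending weakly on its slope. At large scales it is expected
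to follow the KPZ equation \cite{KPZ}
\begin{equation}\label{e:KPZ}
\partial_t h=\partial_x^2h+a(\partial_xh)^2+\xi ,
\end{equation}
where $\xi$ is space-time white noise. The first result of this kind was proved by
Bertini and Giacomin \cite{BG} for an exclusion process with an exact Hopf--Cole
transform.

Hairer and Quastel \cite{HQ} studied continuous models in which the growth speed is an
even function $F$ of the slope. These have no exact Hopf--Cole transform and no known
invariant measure. Convergence to \eqref{e:KPZ} was shown in \cite{HQ} for polynomial $F$,
and by Hairer and Xu \cite{HX} for $F\in\cC^{7+}$ of polynomial growth. Kong and Zhao
\cite{KZ} refined the method of \cite{HX} to reach $F\in\cC^{2+}$. Kong, Wang and Xu
\cite{KWX} used a spectral gap inequality to treat Poisson noise and more general
smoothing operators. The analogous problem for $\Phi^4_3$ was solved with Malliavin
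calculus in \cite{FG}. For a Markovian variant of the model with an explicit invariant
measure, one can instead use energy solutions \cite{GP,Yang}.

The proofs in \cite{HQ,HX,KZ,KWX} share one plan. The solution is expanded in a
regularity structure \cite{Hai}, and each stochastic object in the expansion is shown to
converge after renormalisation. The purpose of this article is to prove the theorem of
\cite{HX} without any such expansion. We use only classical linear parabolic theory,
standard concentration and martingale inequalities, and the It\^o theory of the stochastic
heat equation, which is needed to define the limit.

\subsection{Main result}

Let $\T=\R/\mathbf Z$. In macroscopic variables, the model is
\begin{equation}\label{e:model}
\partial_th_\eps=\partial_x^2h_\eps+\eps^{-1}F(\eps^{1/2}\partial_xh_\eps)+\xi_\eps-C_\eps
\qquad\text{on }\R_+\times\T .
\end{equation}
The following two assumptions are in force throughout.

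\begin{assumption}\label{as:F}
The function $F\in\cC^2(\R)$ is even, and there are $\alpha\in(0,1)$, $M\ge2$ and $C$
such that, for $u\in\R$ and $0<|v|\le1$,
\[
|F(u)|+|F'(u)|+|F''(u)|+|v|^{-\alpha}|F''(u+v)-F''(u)|\le C(1+|u|)^M .
\]
\end{assumption}

\begin{assumption}
We have $\xi_\eps=\rho_\eps*\xi$ with $\rho_\eps(t,x)=\eps^{-3}\rho(t/\eps^2,x/\eps)$,
where $\rho$ is smooth, compactly supported, even in $x$, and has integral $1$.
\end{assumption}

Let $P$ be the heat kernel on the line, and let $X$ be a centred Gaussian variable with
standard deviation $\|\partial_xP*\rho\|_{L^2(\R^2)}$. Set
\[
a=\tfrac12\E F''(X),\qquad \hat a=\E F(X).
\]

\begin{thm}\label{th:main}
Let $\eta=\frac12-\delta\in(0,\frac12)$. There are constants $C_\eps$ with
$\eps C_\eps\to\hat a$ such that the following holds. Suppose that the deterministic
initial data $h_0^\eps\in\cC^1(\T)$ satisfy
\begin{equation}\label{e:data}
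\|h_0^\eps-h_0\|_{\cC^\eta}+\eps^{1-\eta}\|\partial_xh_0^\eps\|_\infty\to0
\end{equation}
for some $h_0\in\cC^\eta(\T)$. Then, for every $T>0$, the solution $h_\eps$ of
\eqref{e:model} converges in probability to the Hopf--Cole solution of \eqref{e:KPZ}
started from $h_0$,
\begin{enumerate}
\item[(a)] uniformly on $[0,T]\times\T$;
\item[(b)] in $\cC([0,T],\cC^\eta(\T))$, if $(M-1)\delta<1$;
\item[(c)] in the parabolic H\"older space $\cC^\eta([0,T]\times\T)$, if
$(M-1)\delta\le\frac12$.
\end{enumerate}
\end{thm}

\begin{rmk}
The hypotheses of \cite{HX} imply ours, after raising $M$ to $2$ if necessary. Their
condition on the data consists of \eqref{e:data} and a bound in $\cC^\gamma$,
$\gamma>\frac32$, at scale $\eps$, which we do not need. Their range of exponents is
$(M+4)\delta<1$. Part (b) covers the whole of this range, and so does (c) when $M\le6$.

For $M>6$, their range also contains exponents with $(M-1)\delta>\frac12$, for instance
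$M=8$ and $\delta=\frac1{13}$. For these, convergence in the parabolic norm up to $t=0$ is
\emph{false}, as Proposition~\ref{pr:sharp} shows. Thus the statement of \cite{HX} is
recovered in full if its H\"older norm is read as a spatial one, and in every case where
it is true if the norm is read as a parabolic one. The range $2M\delta<1$ of \cite{HQ}
lies within (c).
\end{rmk}

\begin{rmk}
The conclusion determines $C_\eps$ up to $o(1)$. It tends to $+\infty$, as stated in
\cite{HX}, when $\hat a>0$. Some such condition is needed, since adding a constant to $F$
shifts $C_\eps$ by a multiple of $\eps^{-1}$.
\end{rmk}

\subsection{Possible generalisations}

\begin{enumerate}
\item \textbf{Other noises.} The central estimate uses the Gaussian law through the
inequalities \eqref{e:gauss}. It is natural to ask whether the argument adapts to other
noises with similar concentration properties. We have not attempted this.
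\item \textbf{Other smoothing mechanisms.} We rely on the maximum principle throughout,
so the higher order operators of \cite{KWX} are out of reach. The method also gives
neither the convergence of models nor the finer expansion $C_\eps=\hat a/\eps+O(1)$, both
of which are by-products of \cite{HX}.
\end{enumerate}

\subsection{Notations}

We write $L=\partial_t-\partial_x^2$, and a prime on a function of $(t,x)$ means
$\partial_x$. From now on $P_t$ is the heat semigroup on $\T$, or its kernel, and
$(P*g)(t)=\int_0^tP_{t-s}g(s)\,ds$. The bracket $\scal{\cdot,\cdot}$ is the scalar
product of $L^2(\T)$. The norm $\|\cdot\|_p$ is the Lebesgue norm on $\T$ or on the strip
$[0,t]\times\T$ under consideration. H\"older norms in space-time refer to the distance
$|t|^{1/2}+|x|$, and $\osc_rf=\sup_{|x-y|\le r}|f(x)-f(y)|$.

We always take $\eps$ small. An event holds \emph{with overwhelming probability} (w.o.p.)
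if its complement has probability $O(\eps^n)$ for every $n$. This property survives
intersections of polynomially many events with uniform bounds. As in \cite{EKY}, $Y\prec
Z$ means that $|Y|\le\eps^{-\kappa}Z$ w.o.p.\ for every $\kappa>0$. Constants in
$\lesssim$ and $O(\cdot)$ may depend on $F,\rho,\eta,T$, on moment exponents, and on the
bound called $R$ below, but not on $\eps$. We fix three scales
$\eps\ll\ell\ll\sqrt\tau\ll r_0\ll1$ by
\[
\ell=\eps^{\alpha/120},\qquad\tau=\ell^{\eta/2},\qquad r_0=\tau^{\eta^2/20}.
\]

\subsection{Organisation of the article}

Section~\ref{s:strategy} outlines the argument. Section~\ref{s:flat} introduces the flat
interface and states the main bound on it, and Section~\ref{s:prelim} draws its first
consequences. Theorem~\ref{th:main} is proved in Section~\ref{s:conv}. The main bound is
proved in Section~\ref{s:bound}. The appendix recalls the standard facts we use about the
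Hopf--Cole solution.

\section{Strategy}\label{s:strategy}

Write $N(p)=\eps^{-1}F(\eps^{1/2}p)$. Instead of expanding around the solution of the
linear equation, we expand around the solution $H$ of the full nonlinear equation started
from $0$. The difference $W$ between any other solution and $H$ satisfies
\[
\cL W\approx c\,(W')^2,\qquad \cL=L-N'(H')\partial_x,\qquad c=\tfrac12F''(\eps^{1/2}H').
\]
The drift $N'(H')$ has size $\eps^{-1/2}$. It disappears in the harmonic coordinate
$\Phi$, defined by $\cL\Phi=0$ and $\Phi(0,x)=x$. If $\Phi'$ is close to $1$, then $\cL$
becomes a small perturbation of $L$.

The key observation is that the bound on $\Phi'-1$ improves itself. The derivatives of $H$
and $\Phi$ with respect to the noise solve linear equations with the same operator $\cL$.
As long as $\Phi'$ is close to $1$, heat kernel estimates show that the derivative of
$\Phi'(t,x)$ has size $t^{1/4}$, up to logarithms. Since $\E\Phi'=1$, Gaussian
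concentration then gives $\Phi'-1\prec t^{1/4}$. A continuity argument closes the loop for
times that are a small power of $\eps$. This replaces all the bounds on stochastic objects
in \cite{HX}. The divergent constants are contained in $\E H$ and are never computed.

Next, $c$ averages to $a$, so $e^{aW}$ nearly solves a linear equation. Over one time step
$\tau$, the evolution of $e^{ah}$ is therefore close to a random linear map. Its mean is
close to $P_\tau$ and its fluctuation is close to multiplication by the noise, so a
Gronwall argument identifies the limit. Barriers in the harmonic coordinate provide the
regularity needed at small scales.

Most of the tools have a history. Removing a drift by a change of coordinate is Zvonkin's
method \cite{Zvo}. It was applied to KPZ in \cite{ZZZ}, where the coordinate is built by
paracontrolled calculus. Bounding a corrector through its sensitivity to the randomness
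comes from stochastic homogenisation \cite{GO}, and the same principle was applied to the
individual terms of a regularity structure in \cite{LOTT,HS}. The averaging of $c$ uses a
perturbed test function as in \cite{Eva}. The gradient bound uses Kruzhkov's doubling of
variables \cite{Kru,AnC}. Approximate Hopf--Cole transforms appear for discrete models in
\cite{DT,AdC}. Closest in spirit is the recent work \cite{LDD} on the critical
two-dimensional problem with uniformly convex $F$. It also restarts from flat data,
differentiates the solution in the noise and averages the Hessian of $F$, but it controls
the slope by a diagram expansion. We have not seen the self-improving bound on $\Phi'$
elsewhere.

\section{The flat interface and the linearised equation}\label{s:flat}

\subsection{The flat interface}

We drop the index from $h_\eps$. If $h^\sharp$ solves \eqref{e:model} with an additional
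term $g$ on the right, then the maximum principle gives
\begin{equation}\label{e:comp}
\|h(t)-h^\sharp(t)\|_\infty\le\|h(0)-h^\sharp(0)\|_\infty+\int_0^t\|g(s)\|_\infty\,ds .
\end{equation}
Taking for $h^\sharp$ a translate of $h$, we get
\begin{equation}\label{e:grad}
\|h'(t)\|_\infty\le\|h'(0)\|_\infty+t\|\xi_\eps'\|_\infty .
\end{equation}
In particular, solutions with $\cC^1$ data are global, and classical for $t>0$.

Let $\tilde F(u)=F(u)\pi(u/|\log\eps|)$, where $\pi$ is smooth, even, compactly supported
and equal to $1$ on $[-2,2]$. Then $\|\tilde F\|_{\cC^{2+\alpha}}\lesssim|\log\eps|^M$.
Put $\tilde N(p)=\eps^{-1}\tilde F(\eps^{1/2}p)$, and define the \emph{flat interface} by
\[
LH=\tilde N(H')+\xi_\eps,\qquad H(0)=0 .
\]
We set
\[
\beta=\tilde N'(H'),\qquad c=\tfrac12\tilde F''(\eps^{1/2}H'),\qquad
\cL=L-\beta\partial_x ,
\]
so that $\eps^{1/2}|\beta|+|c|\lesssim|\log\eps|^M$ for every realisation. By
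stationarity, everything proved about $H$ also holds for the flat interface started at any
other deterministic time.

For $t\le1$, Duhamel's formula gives the standard estimate
\begin{equation}\label{e:heat}
\|w\|_{\cC^{3/4}}+\|w'\|_{\cC^{3/4}}\lesssim\|Lw\|_\infty+\|w(0)\|_{\cC^2}
\quad\text{on }[0,t]\times\T .
\end{equation}
Combine it with $\|w'\|_\infty\lesssim\|w\|_\infty^{3/7}\|w'\|_{\cC^{3/4}}^{4/7}$ and the
maximum principle for $\cL$. This yields, for every realisation, the crude bound
\begin{equation}\label{e:crude}
\|w\|_{\cC^{3/4}}+\|w'\|_{\cC^{3/4}}\le\eps^{-C}\big(\|\cL w\|_\infty+\|w(0)\|_{\cC^2}\big).
\end{equation}

\subsection{The harmonic coordinate}

Let $\chi$ solve $\cL\chi=\beta$ with $\chi(0)=0$, and put
\[
\Phi(t,x)=x+\chi(t,x),\qquad\Theta_t=\sup_{[0,t]\times\T}|\chi'| .
\]
Then $\cL\Phi=0$. If $\Theta_t\le\frac12$, then $\Phi(s,\cdot)$ is a diffeomorphism of
$\T$ for $s\le t$. Writing $V\circ\Phi$ for $V(s,\Phi(s,x))$, the chain rule gives
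\begin{equation}\label{e:change}
\cL(V\circ\Phi)=(\partial_tV-\sigma^2V'')\circ\Phi,\qquad\text{where }\sigma\circ\Phi=\Phi' .
\end{equation}

\begin{lem}\label{le:linear}
There is a universal $c_*\in(0,\frac12]$ with the following property. Let $t\le1$ and
$\Theta_t\le c_*$. Suppose that $\cL w=g$ on $[0,t]\times\T$, with $w(0)=0$ and $g$
H\"older continuous. Then
\begin{equation}\label{e:rep}
w=(P*G)\circ\Phi,\qquad\text{where}\quad
\|G-g\circ\Phi^{-1}\|_p\lesssim\Theta_t\|g\|_p\quad(p=2,4).
\end{equation}
Moreover,
\begin{align}
t^{-1/4}\|w\|_\infty+t^{-1/8}\|w'\|_4
+\sup_{s\le t}\big(t^{-1/2}\|w(s)\|_2+\|w'(s)\|_2\big)&\lesssim\|g\|_2,\label{e:L2}\\
t^{-5/8}\|w\|_\infty+t^{-1/8}\|w'\|_\infty&\lesssim\|g\|_4 .\label{e:L4}
\end{align}
\end{lem}

\begin{proof}
Write $w=V\circ\Phi$ and $G=LV$, which is bounded by Schauder theory. By
\eqref{e:change}, $G=g\circ\Phi^{-1}+(\sigma^2-1)V''$, and $|\sigma^2-1|\le3\Theta_t$.
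The parabolic Calder\'on--Zygmund inequality \cite[Ch.~IV]{LSU} states that
$\|(P*G)''\|_p\le K\|G\|_p$ for $p=2,4$, with $K$ universal. Choosing $c_*\le1/(6K)$, we
obtain $\|G\|_p\lesssim\|g\|_p$ and \eqref{e:rep}.

It remains to prove \eqref{e:L2} and \eqref{e:L4} with $(V,G)$ in place of $(w,g)$. The
bounds at fixed time are the energy estimates for the heat equation. The others follow
from Young's convolution inequality, since on $[0,t]\times\T$ one has
$\|P\|_2\lesssim t^{1/4}$, $\|P\|_{4/3}\lesssim t^{5/8}$ and $\|P'\|_{4/3}\lesssim t^{1/8}$.
\end{proof}

\subsection{The main bound}

\begin{thm}\label{th:flat}
There is a deterministic $v_\eps$ such that, simultaneously for all $t\in[\eps^2,r_0^2]$,
$s\le t$, $x\in\T$ and $r\in[\eps,1]$,
\begin{gather*}
\chi'(s,x)\prec t^{1/4},\qquad\chi(s,x)\prec t^{3/4},\qquad\osc_rH(s)\prec r^{1/2},\\
|H(s,x)-\E H(s,x)|+|\E H(s,x)-v_\eps s|\prec t^{1/4}.
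\end{gather*}
\end{thm}

The proof is in Section~\ref{s:bound}. It uses only the present section and
Section~\ref{s:conc}, and can be read directly after them.

\section{Preliminary bounds}\label{s:prelim}

\subsection{Gaussian concentration}\label{s:conc}

A dot denotes the derivative under a shift of $\xi$ in a direction $\dot\xi$ with
$\|\dot\xi\|_{L^2(\R\times\T)}\le1$, and $|D\Xi|=\sup_{\dot\xi}|\dot\Xi|$. The function
$\dot\xi_\eps=\rho_\eps*\dot\xi$ is smooth, with $\|\dot\xi_\eps\|_2\lesssim1$ and
$\|\dot\xi_\eps\|_\infty\lesssim\eps^{-3/2}$. We use two classical inequalities
\cite{Bog,Pis}:
\begin{equation}\label{e:gauss}
\PP(|\Xi-\E\Xi|\ge u)\le2e^{-u^2/(2\lambda^2)},\qquad
\|\Xi-\E\Xi\|_{L^p(\Omega)}\le C_p\big\||D\Xi|\big\|_{L^p(\Omega)} .
\end{equation}
The first holds if $\Xi$ is $\lambda$-Lipschitz under shifts of $\xi$ by $L^2$ functions.
The second holds for $2\le p<\infty$ if $\Xi$ is Lipschitz and continuously
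differentiable under such shifts. From the second and Markov's inequality we get the
following rules, in which $\lambda\ge\eps^C$ is deterministic.
\begin{enumerate}
\item[(R1)] If $|D\Xi|\le\eps^{-C}$ always and $|D\Xi|\prec\lambda$, then
$\|\Xi-\E\Xi\|_{L^p(\Omega)}\prec\lambda$ for all $p$, and so $\Xi-\E\Xi\prec\lambda$.
\item[(R2)] Suppose that some H\"older norm of a random field on $[0,T]\times\T$ is
$O(\eps^{-C})$ in every $L^p(\Omega)$. If the field is $\prec\lambda$ at each point,
uniformly in the point, then so is its supremum.
\end{enumerate}
For (R2), take a union bound over a grid of polynomial size. For example,
$\|\xi_\eps\|_\infty\prec\eps^{-3/2}$ and $\|\xi_\eps'\|_\infty\prec\eps^{-5/2}$. In every
use of (R2) below, the H\"older bound follows from \eqref{e:grad}, \eqref{e:crude} or
Duhamel's formula.

Since $\tilde N\in\cC^2$, the implicit function theorem applied to the mild formulations
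shows that $H$ and $\chi$ are $\cC^1$ functions of $\xi_\eps\in\cC([0,t]\times\T)$, with
values in $\cC([0,t],\cC^1(\T))$. So is the solution of $\cL U=0$ with fixed smooth data.
Their derivatives vanish at time $0$ and solve
\begin{equation}\label{e:dot}
\cL\dot H=\dot\xi_\eps,\qquad\cL\dot\chi=2c\,\dot H'\Phi',\qquad\cL\dot U=2c\,\dot H'U' .
\end{equation}
By \eqref{e:crude}, these derivatives and their gradients are always bounded by
$\eps^{-C}$, provided that $\|U(0)\|_{\cC^2}\le\eps^{-1}$. This verifies the first
hypothesis of (R1) in all that follows.

\subsection{Averaging of the quadratic coefficient}

Let $r_1=\eps^{7/8}$ and $r_2=\eps^{3/4}$, and let $k_t=r_2^{-2}e^{-t/r_2^2}P_t$. This is
a probability kernel in space-time at scale $r_2$, and we define $k*g$ in the same way as
$P*g$.

\begin{prop}\label{pr:average}
On $[0,r_0^2]\times\T$ we have $\eps^{1/2}\|H'\|_\infty\le|\log\eps|$ w.o.p., and
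$\|k*(c-a)\|_\infty\prec\eps^{\alpha/16}$. Moreover, $\eps v_\eps\to\hat a$.
\end{prop}

The first claim means that, w.o.p., $\tilde F$ can be replaced by $F$ in the definitions
of $H$, $\beta$ and $c$ up to time $r_0^2$.

\begin{proof}
Let $\Psi(t)=\int_{(t-r_1^2)\vee0}^t\partial_xP_{t-s}\xi_\eps(s)\,ds$. Apply Duhamel's
formula from time $(t-r_1^2)\vee0$, with the bound on $\osc_rH$ and
$\|\tilde N\|_\infty\prec\eps^{-1}$. This gives
\begin{equation}\label{e:Psi}
\eps^{1/2}\|H'-\Psi\|_\infty\prec\eps^{1/2}\big(r_1^{-1/2}+r_1\eps^{-1}\big)\lesssim\eps^{1/16}.
\end{equation}
The variable $\eps^{1/2}\Psi(t,x)$ is a centred Gaussian. By scaling, its standard
deviation is $\|(\one_{[0,u]}\partial_xP)*\rho\|_{L^2(\R^2)}$ with
$u=(t\wedge r_1^2)/\eps^2$, up to an exponentially small periodisation error. This is
bounded, so \eqref{e:Psi} and a union bound over a grid give the first claim.

For $t\ge r_1^2$, this standard deviation differs from that of $X$ by
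$O(u^{-1/4})=O(\eps^{1/16})$. Hence
$\eps\,\E H(r_0^2,x)=\int_0^{r_0^2}\E\tilde F(\eps^{1/2}H')\,dt=r_0^2(\hat a+o(1))$, which
gives the last claim.

Put $c_\Psi=\frac12\tilde F''(\eps^{1/2}\Psi)$. Then $\|c-c_\Psi\|_\infty\prec\eps^{\alpha/16}$,
and $\E c_\Psi=a+O(\eps^{\alpha/16})$ for $t\ge r_1^2$. Earlier times contribute
$\prec r_1^2/r_2^2$ to $k*(\E c_\Psi-a)$. It remains to bound $k*(c_\Psi-\E c_\Psi)$ at a
fixed point. Cut time into blocks of length $3r_1^2$. The contributions of the even blocks
are independent and centred, and so are those of the odd blocks. The $j$th contribution is
$O(|\log\eps|^Mm_j)$, where the masses $m_j$ which $k$ gives to the blocks satisfy
$\sum m_j\le1$ and $m_j\le3r_1^2/r_2^2$. By Hoeffding's inequality the sum is
$\prec r_1/r_2=\eps^{1/8}$. We conclude by (R2).
\end{proof}

\subsection{Two barriers}

\begin{lem}\label{le:barrier}
Let $V$ be continuous on $[0,r^2]\times\T$ and solve $\partial_tV=\sigma^2V''+Q$
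classically for $t>0$, where $\sigma,Q$ are functions of $(t,y)$ and
$\frac12\le\sigma\le2$. Let $m>0$. Suppose that $\osc_rV(0)\le m$, and that
$|Q|\le m/r^2$ at every point where $|V'|\le13m/r$. Then
\[
\sup_{t\le r^2}\|V(t)-V(0)\|_\infty\le8m,\qquad\|V'(r^2)\|_\infty\le13m/r .
\]
The second bound remains true if an arbitrary function of $V'$ is added to the equation.
\end{lem}

\begin{proof}
Regard $V$ as a periodic function on $\R$ and rescale to $r=m=1$, so that
$|V(0,y)-V(0,\bar y)|\le1+|y-\bar y|$.

The function $V(0,\bar y)+1+\sqrt{1+(y-\bar y)^2}+6t$ lies strictly above $V$ at $t=0$
and for large $|y|$. At a first point of contact we would have $|V'|\le1$, $V''\le1$ and
$6\le\partial_tV\le4+1$, which is absurd. Taking $y=\bar y$, and arguing in the same way
for $-V$, gives the first bound.

For $z\ge0$ let $\omega(t,z)=1-t+z+(8+4t)(1-e^{-z})$, so that $0<\partial_z\omega\le13$.
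For $y\ge\bar y$, the function $V(t,y)-V(t,\bar y)-\omega(t,y-\bar y)$ is negative at
$t=0$, for large $y-\bar y$, and on the diagonal when $t<1$. Suppose that it first
vanishes at a time $t<1$. At that point $V'(y)=V'(\bar y)=\partial_z\omega$, so any
function of $V'$ cancels in the difference of the equations. Also, both $V''(y)$ and
$-V''(\bar y)$ are at most $\partial_z^2\omega\le-8e^{-z}$. Therefore
\[
3-4e^{-z}=\partial_t\omega\le\partial_tV(y)-\partial_tV(\bar y)\le-4e^{-z}+2 ,
\]
a contradiction. Hence $V(1,y)-V(1,\bar y)\le\omega(1,y-\bar y)\le13(y-\bar y)$, and the
same holds for $-V$.
\end{proof}

\subsection{Regularity at small scales}

Given a constant $A>0$, call a scale $r\in[\eps,r_0]$ \emph{admissible} if
\begin{equation}\label{e:adm}
A^{M-1}r^\eta\big(\eps^{1/2}r^{\eta-1}\big)^{M-2}\le c_0 ,
\end{equation}
where $c_0>0$ is a small constant depending only on $F$. All $r\in[\eps^{1/2},r_0]$ are
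admissible for small $\eps$. Since the left hand side is a power of $r$, every scale
between an admissible one and $r_0$ is admissible.

\begin{prop}\label{pr:scale}
Fix $A>0$ and a deterministic time $s$. W.o.p., the following holds for every solution $h$
of \eqref{e:model} and every admissible $r$. If $\osc_rh(s)\le Ar^\eta$, then
\begin{align}
\|h(s+t)-h(s)+(C_\eps-v_\eps)t\|_\infty&\le30Ar^\eta &&(0\le t\le r^2),\label{e:time}\\
\osc_\varrho h(s+r^2)&\le30A\varrho^\eta&&(\eps\le\varrho\le r).\label{e:space}
\end{align}
\end{prop}

\begin{proof}
Take $s=0$, and put $W=h+C_\eps t-H=V\circ\Phi$ and $m=Ar^\eta$. W.o.p.\ we have
$\eps^{1/2}|H'|\le|\log\eps|$ and
\[
|\cL W|=|N(H'+W')-N(H')-N'(H')W'|\lesssim|\log\eps|^M|W'|^2+\eps^{-1}|\eps^{1/2}W'|^M .
\]
For the inequality, use Taylor's formula if $\eps^{1/2}|W'|\le|\log\eps|$, and bound the
three terms separately otherwise. Where $|V'|\le13m/r$ we have $|W'|\le26m/r$, and thus
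$|\cL W|\,r^2/m\lesssim|\log\eps|^MAr_0^\eta+c_0$. For small $c_0$ and $\eps$,
Lemma~\ref{le:barrier} therefore applies to $V$.

By Theorem~\ref{th:flat}, $|\chi|\le r$ up to time $r^2$. So $\|W(t)-W(0)\|_\infty\le9m$
and $\|W'(r^2)\|_\infty\le26m/r$. Finally, $H$ contributes $\prec r^{1/2}$ to
\eqref{e:time} and $\prec\varrho^{1/2}$ to \eqref{e:space}. This is negligible because
$\eta<\frac12$ and $r_0$ is a positive power of $\eps$.
\end{proof}

\begin{cor}\label{co:reg}
Fix $A>0$ and an admissible scale $r_*$. W.o.p., the following holds for all $t\le T+1$.
If $\osc_rh(0)\le Ar^\eta$ for all $r\le r_0$, and $\osc_{r_0}h(s)\le Ar_0^\eta$ for all
$s\le t$, then
\[
\osc_rh(t)\le70Ar^\eta\qquad\text{for all }r\in[\eps,r_0]\text{ with }r\vee\sqrt t\ge r_* .
\]
\end{cor}

\begin{proof}
Apply Proposition~\ref{pr:scale} at all times $s\in\eps^2\N$ up to $T+1$, with the
constants $A$ and $2A$. If $t\le r^2$, use \eqref{e:time} with $s=0$. If
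$r^2\le t\le r_0^2$, use \eqref{e:space} with $s=0$ at scale $\sqrt t$. If $t>r_0^2$,
choose $s\in\eps^2\N$ with $\sqrt{t-s}\in[r_0/2,r_0]$ and use \eqref{e:space} at that
scale, with the constant $2A$. This covers $r\le r_0/2$, and larger $r$ are covered by the
hypothesis.
\end{proof}

\section{The main convergence theorem}\label{s:conv}

To include the case $a=0$, we write the Hopf--Cole transform as
$\cE(u)=\int_0^ue^{av}\,dv$. It satisfies $\cE'=1+a\cE$ and
\begin{equation}\label{e:add}
\cE(u+v)=\cE(u)+(1+a\cE(u))\,\cE(v).
\end{equation}

\subsection{The renormalisation constant and the one-step map}

Let $\vartheta$ be smooth, bounded and strictly increasing, with bounded derivative and
$\vartheta(u)=u$ on $[-1,1]$. We define $C_\eps$ by the requirement that
\begin{equation}\label{e:zeta}
\zeta=\cE\big(\vartheta(H(\tau,\cdot)-C_\eps\tau)\big)\qquad\text{satisfies}\qquad\E\zeta=0 .
\end{equation}
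This expectation does not depend on $x$, and it is continuous and strictly decreasing in
$C_\eps$. By Theorem~\ref{th:flat}, it has opposite signs at
$v_\eps\pm\eps^{-\kappa}\tau^{-3/4}$ for every small $\kappa>0$. Hence $C_\eps$ is well
defined, and
\begin{equation}\label{e:const}
C_\eps-v_\eps\prec\tau^{-3/4},\qquad\|\zeta\|_\infty\prec\tau^{1/4}.
\end{equation}
In particular $\eps C_\eps\to\hat a$, and w.o.p.\ $\vartheta$ has no effect in
\eqref{e:zeta}.

Let $\cU f=U(\tau)$, where $\cL U=0$ and $U(0)=f$. The one-step map is
\[
\cS f=\zeta+(1+a\zeta)\,\cU f .
\]

\begin{prop}\label{pr:lin}
Fix $R$. W.o.p., the following holds for all smooth $\phi$ with
$\|\partial_x^j\phi\|_\infty\le R\ell^{-j}$ for $j=0,1,2$. The solution of \eqref{e:model}
started from $\phi$ satisfies $\|\cE(h(\tau))-\cS\cE(\phi)\|_\infty\lesssim\ell$.
\end{prop}

\begin{proof}
Let $f=\cE(\phi)$, let $U$ be as above, and let $W=\cE^{-1}(U)$. By the maximum principle
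$W$ is well defined and $|W|\le R$. It solves $\cL W=a(W')^2$. Since
$\cL(U-f\circ\Phi)=(\Phi')^2f''\circ\Phi$, the bound \eqref{e:L4} gives
$\|W'\|_\infty\lesssim\ell^{-2}$. Then \eqref{e:heat} gives
$\|(W')^2\|_{\cC^{3/4}}\prec\eps^{-1/2}\ell^{-6}$.

Define a corrector by
\[
(L+r_2^{-2})w=(c-a)(W')^2,\qquad w(0)=0 .
\]
Then $r_2^{-2}w=k*\big((c-a)(W')^2\big)$ and $\|w'\|_\infty\prec r_2\ell^{-4}$. Freezing
$(W')^2$ in the convolution and using Proposition~\ref{pr:average}, we obtain
\[
r_2^{-2}\|w\|_\infty\prec\eps^{\alpha/16}\ell^{-4}+r_2^{3/4}\eps^{-1/2}\ell^{-6}
\lesssim\eps^{\alpha/16}\ell^{-6}=\ell^{3/2}.
\]
Let $h^\sharp=H+W+w-C_\eps t$. By Taylor's formula for $N$ at $H'$, it solves
\eqref{e:model} up to the error
\[
-r_2^{-2}w-\beta w'-c\,(2W'+w')w'+O\big(|\log\eps|^M\eps^{\alpha/2}|W'+w'|^{2+\alpha}\big).
\]
Since $\beta w'\prec\eps^{1/4}\ell^{-4}$, each term is $\prec\ell^{3/2}$. By
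\eqref{e:comp}, $h(\tau)$ is within $\ell$ of $H(\tau)-C_\eps\tau+W(\tau)$. Now apply
\eqref{e:add}. None of the events used depends on $\phi$.
\end{proof}

\subsection{Mean and fluctuation of one step}

\begin{prop}\label{pr:step}
Let $f$ and $\varphi$ be smooth and deterministic, with $\|f\|_{\cC^\eta}\le R$,
$\|f\|_{\cC^2}\le\eps^{-1}$ and $\|\varphi\|_{\cC^4}\le1$. Then, for every $p\ge2$,
\begin{gather}
|\E\scal{\cS f,\varphi}-\scal{f,P_\tau\varphi}|\lesssim\tau^{6/5},\label{e:mean}\\
\Big\|\scal{\cS f-\E\cS f,\varphi}-\int_0^\tau\scal{(1+af)\varphi,\xi}\Big\|_{L^p(\Omega)}
\lesssim\tau^{1/2+\eta/3}.\label{e:fluct}
\end{gather}
\end{prop}

\begin{proof}
Since $\E\zeta=0$, the map $f\mapsto\E\cS f$ is linear. It is bounded on $\cC(\T)$ and
commutes with translations and reflections. It is therefore a convolution with an even
measure, and $\E\scal{\cS f,\varphi}=\scal{f,\E\cS\varphi}$. By \eqref{e:change},
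\[
\cL\big((\varphi+t\varphi'')\circ\Phi\big)
=(1-(\Phi')^2)\,\varphi''\circ\Phi-t(\Phi')^2\varphi''''\circ\Phi\prec\tau^{1/4}
\]
on $[0,\tau]\times\T$. The maximum principle and $\chi\prec\tau^{3/4}$ give
\[
\|\cU\varphi-\varphi-\chi(\tau)\varphi'-\tau\varphi''\|_\infty\prec\tau^{5/4}.
\]
Multiply by $1+a\zeta$ and take expectations, using \eqref{e:crude} on the exceptional
event. Reflecting the noise about $x$ preserves $\zeta(x)$ and changes the sign of
$\chi(\tau,x)$, because $F$ and $\rho$ are even. The term containing $\chi$ thus has mean
zero. As $\E(1+a\zeta)=1$, we get $\E\cS\varphi=P_\tau\varphi+O(\tau^{6/5})$, which proves
\eqref{e:mean}.

For \eqref{e:fluct}, put $\psi=(1+af)\varphi$. The Gaussian variable
$\int_0^\tau\scal{\psi,\xi-\xi_\eps}$ has standard deviation $O(\eps^\eta)$. By (R1), it
suffices to show that $\Xi=\scal{\cS f,\varphi}-\int_0^\tau\scal{\psi,\xi_\eps}$ satisfies
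$|D\Xi|\prec\tau^{1/2+\eta/2}$. W.o.p.,
\begin{equation}\label{e:Xi}
\dot\Xi=\scal{(1+a\zeta)(1+a\,\cU f)\varphi,\dot H(\tau)}
+\scal{(1+a\zeta)\varphi,\dot U(\tau)}-\int_0^\tau\scal{\psi,\dot\xi_\eps}.
\end{equation}
Lemma~\ref{le:barrier}, applied to $U\circ\Phi^{-1}$ with $Q=0$ and $r=\sqrt t$, gives
\[
\|\cU f-f\|_\infty\lesssim\tau^{\eta/2},\qquad\|U'(t)\|_\infty\lesssim t^{(\eta-1)/2}.
\]
By \eqref{e:dot} and \eqref{e:L2}, $\|\dot H(\tau)\|_2\lesssim\tau^{1/2}$ and
$\sup_t\|\dot H'(t)\|_2\lesssim1$. Hence
$\|\dot U(\tau)\|_2\prec\tau^{1/2}\|\dot H'U'\|_2\lesssim\tau^{1/2+\eta/2}$, which bounds
the second term of \eqref{e:Xi}.

For the first term, write $\dot H=(P*G)\circ\Phi$ as in \eqref{e:rep}. Recall that $\psi$
is bounded in $\cC^\eta$, that $\zeta,\chi'\prec\tau^{1/4}$, and that
$|\chi|\le\sqrt\tau$. Up to errors $O(\tau^{1/2+\eta/2})$, this term is then equal in turn
to
\[
\scal{\psi,\dot H(\tau)},\qquad
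\scal{\psi,(P*G)(\tau)}=\int_0^\tau\scal{P_{\tau-s}\psi,G(s)}\,ds,\qquad
\int_0^\tau\scal{\psi,\dot\xi_\eps\circ\Phi^{-1}},\qquad
\int_0^\tau\scal{\psi,\dot\xi_\eps}.
\]
The second and fourth expressions arise from the change of variables $y=\Phi(s,x)$. The
third uses \eqref{e:rep} and $\|P_{\tau-s}\psi-\psi\|_\infty\lesssim\tau^{\eta/2}$. The
fourth cancels the last term of \eqref{e:Xi}.
\end{proof}

\subsection{Identification of the limit}

Let $\bar h_\eps$ be the Hopf--Cole solution started from $h_0^\eps$, and let
$\bar z=\cE(\bar h_\eps)$. By Appendix~\ref{s:app}, $\bar h_\eps$ converges in probability
in $\cC^\eta([0,T+1]\times\T)$ to the Hopf--Cole solution started from $h_0$. The next
proposition therefore implies Theorem~\ref{th:main}(a).

\begin{prop}\label{pr:unif}
With probability tending to $1$, we have $|h-\bar h_\eps|\le r_0^{1/2}$ on
$[0,T]\times\T$.
\end{prop}

\begin{proof}
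\emph{Step 1: discretisation.} Let $t_j=j(\tau+2\eps)$, for those $j$ with $t_j\le T+1$,
and let $I_j=[t_j+2\eps,t_{j+1}]$. Let $\cS_j$ be the one-step map built on $I_j$, and let
$\cG_j$ be generated by $\xi$ up to time $t_j+\eps$. The mollifier has time range
$O(\eps^2)$. Hence $z_j=\cE(h(t_j))$ is $\cG_j$-measurable, while $\cS_j$ is independent
of $\cG_j$ and $\cG_{j+1}$-measurable.

Fix a large $R$. Let $B_j\in\cG_j$ be the event that
\[
\|h(t_i)\|_\infty\le R\quad\text{and}\quad\osc_rh(t_i)\le Rr^\eta
\qquad\text{for all }i\le j\text{ and }r\ge\ell .
\]
Let $\phi_j$ be a mollification of $h(t_j)$ at scale $\ell$, and let
$f_j=\one_{B_j}\cE(\phi_j)$. Then $\|f_j\|_{\cC^\eta}\lesssim1$ and
$\|f_j\|_{\cC^2}\lesssim\ell^{-2}$.

By \eqref{e:const}, $(C_\eps-v_\eps)r^2\prec r^{1/2}$ for $r^2\le2\tau$. So \eqref{e:time},
at the scales $\ell$ and $\sqrt{\tau+2\eps}$, shows that w.o.p.\ we have on $B_j$
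\begin{equation}\label{e:short}
\|h(t_j+2\eps)-\phi_j\|_\infty\lesssim\ell^\eta=\tau^2,\qquad
\sup_{t\in[t_j,t_{j+1}]}\|h(t)-h(t_j)\|_\infty\lesssim\tau^{\eta/2}.
\end{equation}
With \eqref{e:comp} and Proposition~\ref{pr:lin}, it follows that w.o.p.\ we have on $B_j$
\begin{equation}\label{e:scheme}
z_j=f_j+O(\tau^2),\qquad z_{j+1}=\cS_jf_j+O(\tau^2).
\end{equation}

\emph{Step 2: comparison with the stochastic heat equation.} Fix $n$ and $x$. Let
$\theta=\tau^{\eta/10}$ and $\varphi_j=P_{t_n-t_{j+1}+\theta}(x-\cdot)$ for $-1\le j<n$,
so that $\|\varphi_j\|_{\cC^4}\lesssim\theta^{-5/2}$. Apply Proposition~\ref{pr:step}
conditionally on $\cG_j$. Together with \eqref{e:scheme}, it shows that w.o.p.\ we have on
$B_j$
\[
\scal{z_{j+1},\varphi_j}=\scal{z_j,\varphi_{j-1}}+\int_{I_j}\scal{(1+af_j)\varphi_j,\xi}
+\cM_j+O(\tau^{6/5}\theta^{-5/2}).
\]
Here $\cM_j$ is the variable in \eqref{e:fluct} built from $\cS_j,f_j,\varphi_j$. The
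$\cM_j$ are martingale differences, and Burkholder's inequality gives
$\|\sum_j\cM_j\|_{L^p(\Omega)}\lesssim\tau^{\eta/3}\theta^{-5/2}\le r_0$. On $B_n$ we also
have $\|z_n-P_\theta z_n\|_\infty\lesssim\theta^{\eta/2}=r_0$. Summing over $j$, we find
that on $B_n$
\begin{equation}\label{e:mild}
z_n(x)=P_{t_n+\theta}z_0(x)+\sum_{j<n}\int_{I_j}\scal{(1+af_j)\varphi_j,\xi}
+O_{L^p(\Omega)}(r_0).
\end{equation}
The exceptional event is harmless, because $\one_{B_n}z_n$ is bounded and the stochastic
integral has bounded moments.

The identity \eqref{e:mild} also holds with $\bar z(t_n)$ and $\bar z(t_j)$ in place of
$z_n$ and $f_j$. To see this, apply $P_\theta$ to \eqref{e:SHE}, freeze the integrand on
each $I_j$, and discard the gaps between these intervals. By \eqref{e:moments}, the error
is $O(\theta^{\eta/2}+\tau^{\eta/2}\theta^{-5/2})=O(r_0)$ in $L^p(\Omega)$.

Let $d_n=\sup_x\|\one_{B_n}(z_n(x)-\bar z(t_n,x))\|_{L^p(\Omega)}$. Subtract the two
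identities, and insert $\one_{B_j}$ in the $j$th integral, as we may on $B_n$. Since
$\|\varphi_j\|_2^2\lesssim(t_n-t_j)^{-1/2}$, the inequalities of Burkholder and Minkowski
give
\[
d_n^2\lesssim r_0^2+\sum_{j<n}\tau\,(t_n-t_j)^{-1/2}\,d_j^2 .
\]
After multiplication by $e^{-Kt_n}$ with $K$ large, the sum is absorbed into
$\max_ne^{-Kt_n}d_n^2$. Thus $d_n\lesssim r_0$ for every $p$. Consequently, w.o.p.,
\begin{equation}\label{e:close}
\one_{B_n}|z_n(x)-\bar z(t_n,x)|\le r_0^{2/3}
\qquad\text{for all $n$ and all $x$ in a grid of mesh $\ell$.}
\end{equation}

\emph{Step 3: removal of the localisation.} Let $A=R/210$, and assume that
$\|\bar h_\eps\|_{\cC^\eta([0,T+1]\times\T)}\le A$. For large $R$, this has probability
arbitrarily close to $1$, uniformly in small $\eps$. Assume also \eqref{e:short},
\eqref{e:close}, and the conclusion of Corollary~\ref{co:reg} with the constant $3A$ and
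$r_*=\ell$. We show by induction that every $B_n$ holds.

This is clear for $n=0$. If $B_n$ holds, then \eqref{e:close} and \eqref{e:short} give
$|h-\bar h_\eps|\lesssim r_0^{2/3}$ up to time $t_{n+1}$, and hence
$|h-\bar h_\eps|\le r_0^{1/2}$ there. For $t\le t_{n+1}$ and $r\ge r_0$, it follows that
$\|h(t)\|_\infty\le R$ and $\osc_rh(t)\le3Ar^\eta$. Corollary~\ref{co:reg} now gives
$B_{n+1}$. The bound claimed in the proposition was obtained along the way.
\end{proof}

\subsection{Convergence in H\"older norms}

\begin{proof}[Proof of Theorem~\ref{th:main}(b) and (c)]
By Proposition~\ref{pr:unif}, the $\eta$-H\"older quotients of $h-\bar h_\eps$ over
distances at least $r_0$ are $O(r_0^\delta)$. Fix a small $A>0$. By Appendix~\ref{s:app},
the quotients of $\bar h_\eps$ over distances at most $r_0$ are below $A/2$ with
probability tending to $1$. It suffices to show that those of $h$ are $O(A)$, with a
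constant independent of $A$. We may assume that, for $r\le r_0$ and $t\le T$,
\begin{equation}\label{e:known}
\begin{aligned}
\osc_rh(0)&\le Ar^\eta,&\|h'(0)\|_\infty&\le A\eps^{\eta-1},\\
\osc_{r_0}h(t)&\le Ar_0^\eta,\qquad&\|h(r_0^2)-h(0)\|_\infty&\le Ar_0^\eta .
\end{aligned}
\end{equation}

\emph{Spatial distances $r\in[\eps,r_0]$.} At the scale $\eps^{1-\delta}$, the left hand
side of \eqref{e:adm} equals $A^{M-1}\eps^{\eta(1-(M-1)\delta)}$. Under the hypothesis of
(b), $r_*=\eps^{1-\delta+\kappa}$ is therefore admissible for some $\kappa\in(0,\delta)$.
Corollary~\ref{co:reg} gives $\osc_rh(t)\lesssim Ar^\eta$ when $t\ge r_*^2$.

For $t\le r_*^2$ we use concentration. Translation invariance of the noise and
\eqref{e:comp} imply $\osc_r\E h(t)\le\osc_rh(0)$. Also,
$\int_0^t\|\dot\xi_\eps(s)\|_\infty\,ds\lesssim(t/\eps)^{1/2}\le\eps^{\eta+\kappa}$, so by
\eqref{e:comp} the variable $h(t,x)$ is $O(\eps^{\eta+\kappa})$-Lipschitz in the noise. By
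\eqref{e:gauss} and (R2), w.o.p.\ $|h-\E h|\le A\eps^\eta$ on $[0,r_*^2]\times\T$. Hence
$\osc_rh(t)\le3Ar^\eta$ there.

\emph{Spatial distances below $\eps$.} It suffices to show that
\begin{equation}\label{e:lip}
\|h'(t)\|_\infty\lesssim A\eps^{\eta-1}\qquad(t\le T).
\end{equation}
For $t\le\eps^2$, this follows from \eqref{e:grad} and \eqref{e:known}. For $t\ge\eps^2$,
apply the last assertion of Lemma~\ref{le:barrier} to $h$ on $[t-\eps^2,t]$, with
$\sigma=1$, $Q=\xi_\eps\prec\eps^{-3/2}$ and $m=70A\eps^\eta$. This proves (b).

\emph{Time increments.} At the scale $\eps$, the left hand side of \eqref{e:adm} equals
$A^{M-1}\eps^{1/2-(M-1)\delta}$. Under the hypothesis of (c), and for $A$ small, all
scales in $[\eps,r_0]$ are thus admissible for the constant $70A$. Comparing
\eqref{e:time} at $s=0$ and $r=r_0$ with \eqref{e:known}, we find
$|C_\eps-v_\eps|\lesssim Ar_0^{\eta-2}$. Then \eqref{e:time}, applied at all times in
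$\eps^2\N$, gives
\[
\|h(t)-h(s)\|_\infty\lesssim A|t-s|^{\eta/2}\qquad\text{for }\eps^2\le|t-s|\le r_0^2 .
\]
For $|t-s|\le\eps^2$, the same bound follows from Duhamel's formula and \eqref{e:lip}.
Indeed, $1+M\delta\le2-\eta$, so that
$\|Lh\|_\infty\lesssim\eps^{-1}+A^M\eps^{-1-M\delta}+\|\xi_\eps\|_\infty\lesssim A\eps^{\eta-2}$.
\end{proof}

\subsection{Sharpness of the range of exponents}

\begin{prop}\label{pr:sharp}
Let $F(u)=(1+u^2)^{M/2}$ and $(M-1)\delta>\frac12$. There are smooth initial data which
satisfy \eqref{e:data} with $h_0=0$, as well as
$\eps^{\gamma-\eta}\|h_0^\eps\|_{\cC^\gamma}\to0$ for all $\gamma\in(1,2)$, and for which
the convergence in Theorem~\ref{th:main}(c) fails for every choice of $C_\eps$.
\end{prop}

\begin{proof}
Let $\kappa>0$ be small, $b=\eps^{\eta+\kappa}$ and $n=\lceil1/\eps\rceil$. The data
$h_0^\eps(x)=b\cos(2\pi nx)$ have the stated properties. By Theorem~\ref{th:main}(a), we
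need only consider $C_\eps=O(\eps^{-1})$.

As long as $\|h(t)-h(0)\|_\infty\le b/2$, we have $\int_\T|h'(t)|\ge b/\eps$. Jensen's
inequality then gives $\int_\T N(h')\ge S:=\eps^{-1-M(\delta-\kappa)}$. Since
$M(\delta-\kappa)>\frac12$, w.o.p.\ $S$ dominates $\xi_\eps$ and $C_\eps$, and the spatial
mean of $h$ grows at rate at least $S/2$. Hence $\|h(t)-h(0)\|_\infty$ reaches $b/2$ by
the time $b/S$. The parabolic $\cC^\eta$ norm of $h$ is therefore at least
\[
\tfrac12\,b\,(b/S)^{-\eta/2}
=\tfrac12\,\eps^{\kappa-\frac\eta2\left((M-1)(\delta-\kappa)-\frac12\right)},
\]
which diverges if $\kappa$ is small enough.
\end{proof}

\section{A pointwise bound on the flat interface}\label{s:bound}

It remains to prove Theorem~\ref{th:flat}.

\subsection{Sensitivity to the noise}

Let $t\le r_0^2$ and suppose that $\Theta_t\le c_*$. Applying \eqref{e:L2} to the first
equation in \eqref{e:dot}, we get on $[0,t]\times\T$
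\begin{equation}\label{e:dH}
\|\dot H\|_\infty\lesssim t^{1/4},\qquad\|\dot H'\|_4\lesssim t^{1/8},\qquad
|\dot H(s,x)-\dot H(s,y)|\lesssim|x-y|^{1/2}.
\end{equation}
The source in the second equation thus has $L^4$ norm $O(|\log\eps|^Mt^{1/8})$, and
\eqref{e:L4} gives
\begin{equation}\label{e:dchi}
\|\dot\chi'\|_\infty\lesssim|\log\eps|^Mt^{1/4},\qquad
\|\dot\chi\|_\infty\lesssim|\log\eps|^Mt^{3/4}.
\end{equation}
The means are given by symmetry. By translation invariance, $e(s)=\E H(s,x)$ does not
depend on $x$. By reflection about $x$, we have $\E\chi(s,x)=0$, and hence
$\E\chi'(s,x)=0$.

\subsection{The continuity argument}

Shift the noise along a line in a direction of $L^2$. By \eqref{e:dchi}, the derivative of
$\Theta_t$ along this line is $O(|\log\eps|^Mr_0^{1/2})$ wherever $\Theta_t<c_*$. The
truncated variable $\Theta_t\wedge c_*$ is therefore \emph{globally} Lipschitz, with a
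constant of that order.

The function $\mu(t)=\E(\Theta_t\wedge c_*)$ is continuous and vanishes at $0$. Let
$t_\eps$ be the largest $t\le r_0^2$ with $\mu(t)\le c_*/2$. By the first inequality in
\eqref{e:gauss}, $\Theta_{t_\eps}<c_*$ w.o.p. Hence \eqref{e:dchi} holds w.o.p.\ with
$t=t_\eps$, and (R1) and (R2) give $\Theta_{t_\eps}\prec r_0^{1/2}$. Thus
$\mu(t_\eps)\to0$. By continuity of $\mu$, this forces $t_\eps=r_0^2$ for small $\eps$.

Consequently \eqref{e:dH} and \eqref{e:dchi} hold w.o.p.\ for all $t\le r_0^2$. Apply (R1)
and (R2) to $\chi'$, $\chi$ and $H-e$, and in the same way to $H(s,x)-H(s,y)$ for
$|x-y|\le r$, for dyadic values of $t$ and $r$. This gives all the bounds of
Theorem~\ref{th:flat} except the one on the mean.

\subsection{The mean height}

Let $\Delta(s)=\E\|H(s)-e(s)\|_\infty$. We have just seen that $\Delta(s)\prec t^{1/4}$
for $s\le t$ and $t\in[\eps^2,r_0^2]$. Let $H^s$ be the flat interface started at time
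$s$. The comparison principle for the equation with $\tilde N$ gives, for all $u\ge0$,
\[
\|H(s+u)-e(s)-H^s(s+u)\|_\infty\le\|H(s)-e(s)\|_\infty .
\]
Taking expectations, $|e(s+u)-e(s)-e(u)|\le\Delta(s)$. By induction,
$|e(ns)-ne(s)|\le n\Delta(s)$ for all $n$. Define $v_\eps=\limsup_{u\to\infty}e(u)/u$.
Since $\tilde N$ is bounded, $e$ is Lipschitz, so this limit superior is finite and can be
taken along the multiples of $s$. Dividing by $n$, we obtain
$|e(s)-v_\eps s|\le\Delta(s)$. This completes the proof of Theorem~\ref{th:flat}.\qed

\appendix

\section{The Hopf--Cole solution}\label{s:app}

For deterministic $z_0\in\cC(\T)$, let $\bar z$ be the It\^o solution of
\begin{equation}\label{e:SHE}
\bar z(t,x)=P_tz_0(x)+\int_0^t\scal{P_{t-s}(x-\cdot)\,(1+a\bar z(s)),\xi(ds)} .
\end{equation}
We use two classical facts. First, for every $p<\infty$ and $\eta'<\frac12$, the affine
map $z_0\mapsto\bar z-P_\cdot z_0$ is continuous from $\cC(\T)$ to
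$L^p\big(\Omega,\cC^{\eta'}([0,T+1]\times\T)\big)$; see \cite[Ch.~3]{Wal}. In particular,
\begin{equation}\label{e:moments}
\big\|\|\bar z\|_{\cC^\eta([0,T+1]\times\T)}\big\|_{L^p(\Omega)}\lesssim1+\|z_0\|_{\cC^\eta}.
\end{equation}
Second, $Z=1+a\bar z$ solves $LZ=aZ\xi$, and it is almost surely strictly positive if
$Z(0)$ is \cite{Mue}.

The Hopf--Cole solution started from $h_0$ is $\bar h=\cE^{-1}(\bar z)$, where
$z_0=\cE(h_0)$. It equals $a^{-1}\log Z$ if $a\ne0$, and it solves the additive stochastic
heat equation if $a=0$.

The heat flow is bounded from $\cC^\eta(\T)$ to $\cC^\eta([0,T+1]\times\T)$, and
composition with a smooth function is continuous on $\cC^\eta$. Under \eqref{e:data}, it
follows that $\bar h_\eps\to\bar h$ in probability in $\cC^\eta([0,T+1]\times\T)$. Each
$\bar h_\eps$ belongs to $\cC^{\eta'}$ for $\eta'\in(\eta,\frac12)$, because
$h_0^\eps\in\cC^1$. Hence the $\eta$-H\"older quotients of $\bar h$ vanish uniformly at
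small distances, almost surely. Those of $\bar h_\eps$ over distances at most $r_0$
therefore tend to $0$ in probability.

\begin{thebibliography}{LOTT24}
\small
\bibitem[AdC22]{AdC} A.~Adhikari and S.~Chatterjee. An invariance principle for the 1D KPZ
equation. arXiv:2208.02492.
\bibitem[AnC09]{AnC} B.~Andrews and J.~Clutterbuck. Lipschitz bounds for solutions of
quasilinear parabolic equations in one space variable. \emph{J. Differential Equations}
246 (2009).
\bibitem[BG97]{BG} L.~Bertini and G.~Giacomin. Stochastic Burgers and KPZ equations from
particle systems. \emph{Comm. Math. Phys.} 183 (1997).
\bibitem[Bog98]{Bog} V.~I. Bogachev. \emph{Gaussian measures}. Amer. Math. Soc., 1998.
\bibitem[DT16]{DT} A.~Dembo and L.-C. Tsai. Weakly asymmetric non-simple exclusion process
and the Kardar--Parisi--Zhang equation. \emph{Comm. Math. Phys.} 341 (2016).
\bibitem[EKY13]{EKY} L.~Erd\H os, A.~Knowles and H.-T. Yau. Averaging fluctuations in
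resolvents of random band matrices. \emph{Ann. Henri Poincar\'e} 14 (2013).
\bibitem[Eva89]{Eva} L.~C. Evans. The perturbed test function method for viscosity
solutions of nonlinear PDE. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).
\bibitem[FG19]{FG} M.~Furlan and M.~Gubinelli. Weak universality for a class of 3d
stochastic reaction-diffusion models. \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem[GO11]{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic
homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).
\bibitem[GP16]{GP} M.~Gubinelli and N.~Perkowski. The Hairer--Quastel universality result
at stationarity. \emph{RIMS K\^oky\^uroku Bessatsu} B59 (2016).
\bibitem[Hai14]{Hai} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.}
198 (2014).
\bibitem[HQ18]{HQ} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ.
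\emph{Forum Math. Pi} 6 (2018), e3.
\bibitem[HS24]{HS} M.~Hairer and R.~Steele. The BPHZ theorem for regularity structures via
the spectral gap inequality. \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem[HX19]{HX} M.~Hairer and W.~Xu. Large scale limit of interface fluctuation models.
\emph{Ann. Probab.} 47 (2019), 3478--3550. We refer to the statement in arXiv:1802.08192.
\bibitem[KPZ86]{KPZ} M.~Kardar, G.~Parisi and Y.-C. Zhang. Dynamic scaling of growing
interfaces. \emph{Phys. Rev. Lett.} 56 (1986).
\bibitem[Kru79]{Kru} S.~N. Kruzhkov. Quasilinear parabolic equations and systems with two
independent variables. \emph{Trudy Sem. Petrovsk.} 5 (1979).
\bibitem[KWX24]{KWX} F.~Kong, H.~Wang and W.~Xu. Hairer--Quastel universality for KPZ --
polynomial smoothing mechanisms, general nonlinearities and Poisson noise.
arXiv:2403.06191.
\bibitem[KZ22]{KZ} F.~Kong and W.~Zhao. A frequency-independent bound on trigonometric
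polynomials of Gaussians and applications. arXiv:2208.05200.
\bibitem[LDD26]{LDD} M.~H. Le, L.~M. Doan and T.~N. Do. Universality of the critical
two-dimensional KPZ field for non-quadratic growth equations. arXiv:2612.30116.
\bibitem[LOTT24]{LOTT} P.~Linares, F.~Otto, M.~Tempelmayr and P.~Tsatsoulis. A
diagram-free approach to the stochastic estimates in regularity structures.
\emph{Invent. Math.} 237 (2024).
\bibitem[LSU68]{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva.
\emph{Linear and quasi-linear equations of parabolic type}. Amer. Math. Soc., 1968.
\bibitem[Mue91]{Mue} C.~Mueller. On the support of solutions to the heat equation with
noise. \emph{Stochastics Stochastics Rep.} 37 (1991).
\bibitem[Pis86]{Pis} G.~Pisier. Probabilistic methods in the geometry of Banach spaces.
\emph{Lecture Notes in Math.} 1206, Springer, 1986.
\bibitem[Wal86]{Wal} J.~B. Walsh. An introduction to stochastic partial differential
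equations. \emph{Lecture Notes in Math.} 1180, Springer, 1986.
\bibitem[Yan20]{Yang} K.~Yang. Hairer--Quastel universality in non-stationarity via energy
solution theory. arXiv:2011.00012.
\bibitem[Zvo74]{Zvo} A.~K. Zvonkin. A transformation of the phase space of a diffusion
process that removes the drift. \emph{Math. USSR Sb.} 22 (1974).
\bibitem[ZZZ20]{ZZZ} X.~Zhang, R.~Zhu and X.~Zhu. Singular HJB equations with applications
to KPZ on the real line. arXiv:2007.06783.
\end{thebibliography}

\end{document}
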